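\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Ai}{\mathrm{Ai}}

\begin{document}

\title{The One-dimensional KPZ Equation and its Distance\\ to the KPZ Fixed Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Under a factorization assumption, Prolhac and Spohn derived the convergence of the $n$-point generating function of the sharp wedge KPZ equation to the distribution of the Airy process. Convergence has since been proved for general initial data, but without a rate. We show that, uniformly over initial data lying below a parabola, the KPZ equation can be coupled to the KPZ fixed point so that with high probability the two unscaled height profiles differ by at most a power of $\log t$. The coupling holds jointly at finitely many times. It gives the rate of convergence $t^{-1/3}$, up to logarithms, and this exponent is optimal.
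\end{abstract}

\section{Introduction}

This paper compares two random interfaces. The first solves the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}, which in suitable units is
\begin{equation}\label{KPZ}
\partial_t h=\tfrac12(\partial_x h)^2+\tfrac12\partial_x^2h+\eta ,
\end{equation}
with $\eta$ a normalized space-time white noise. At time $t$ the fluctuations have size
\[
\alpha=(t/2)^{1/3}
\]
and are correlated over distances of order $\alpha^2$.

The second interface is the KPZ fixed point \cite{MQR}. It is conveniently described through the directed landscape $\cL(x,s;y,s')$ of \cite{DOV}, the scaling limit of Brownian last passage percolation. To match the units of (\ref{KPZ}), our $\cL$ is the landscape of \cite{DOV} evaluated at half of each of its four arguments. Then
\[
\cL(0,0;y,t)=\alpha\,\mathcal A(y/2\alpha^2)-y^2/2t
\]
in law as a function of $y$, where $\mathcal A$ is the Airy process \cite{PrS}. The fixed point started from $\fh_0$ is
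\begin{equation}\label{FP}
\fh(y,t)=\sup_x\big(\fh_0(x)+\cL(x,0;y,t)\big),
\end{equation}
see \cite{NQR}. Its $n$-point distributions are Fredholm determinants \cite{MQR}.

For the sharp wedge, the one-point law of $h$ is known exactly \cite{ACQ,SS}. It approaches the Tracy-Widom law with a correction of order $t^{-1/3}$. Prolhac and Spohn \cite{PS} treated $n$ points by the replica method and obtained the Airy process in the limit. They had to assume a factorization which is not an identity and which amounts to dropping a cross term \cite{ISS}. Convergence to the fixed point was later proved for general initial data by Quastel and Sarkar \cite{QS} and by Vir\'ag \cite{V}. Wu \cite{Wu} proved convergence to the directed landscape. These results are qualitative. To my knowledge a rate has been available only at a single point, and only for initial data with an exact formula.

Our goal is to determine the rate for general initial data, for the entire profile, and at several times. We replace the replicas by a product of random matrices, with which both interfaces can be built from one Dyson Brownian motion.

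Two earlier ideas are close to ours. At one point and for the sharp wedge, exact identities between the KPZ equation and the edge of a random matrix were found by Borodin and Gorin \cite{BG} and by Gorin and Sodin \cite{GS}. On the side of the fixed point, we use the ``down-the-middle'' representation of the Airy sheet of Dauvergne and Syed \cite{DS}. The main work here is to derive a matrix analogue of that representation and to compare the two with an error that does not depend on the dimension.

Section~\ref{sec:main} introduces the matrix model and states the main result. In Section~\ref{sec:sum} we sum over the eigenvectors. The outcome is used in Section~\ref{sec:gen} to construct the coupling and to estimate the $n$-point generating function. Two auxiliary lemmas are proved in the appendices.

\section{Matrix approach and main result}\label{sec:main}

We use the Cole-Hopf solution $h=\log Z$, where
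\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+\eta Z,\qquad Z(\cdot,0)=\mu ,
\end{equation}
and $\mu$ is a positive measure. The sharp wedge is $\mu=\delta_0$. For an integer $N$ we set
\begin{equation}\label{par}
b=\log t,\quad \ell=\lceil b\alpha^2\rceil,\quad K=\lceil b^7\rceil,\quad a=N^{1/3}/\alpha,\quad T=\alpha^3a .
\end{equation}
Thus $N=a^2T$. Throughout, $t$ is large and $N$ is large depending on $t$. Except in Appendix~\ref{app:she}, the constants $c,C>0$ do not depend on $t$, $N$ or $\mu$.

Let $A(\tau)$ be an upper triangular $N\times N$ matrix with independent entries. On the diagonal, $A_{jj}=\frac12B_j(\tau)+\frac18\tau$ with $B_j$ a standard Brownian motion. Above the diagonal, $A_{ij}$ is a standard complex Brownian motion, $\E|A_{ij}(\tau)|^2=\tau$. Consider the It\^o equation
\[
dX=X\,dA,\qquad X_0=1 .
\]
With $\|\cdot\|$ the Hilbert-Schmidt norm, put
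\begin{equation}\label{Y}
Y(x,y)=e^{-2aT-a(y-x)}\,\|X_x^{-1}X_{T+y}\|^2,\qquad x,y\in[0,\ell].
\end{equation}
Up to a random factor of order one, $Y$ acts on a given initial condition like the propagator of (\ref{SHE}).

\begin{lemma}\label{lem:she}
Let $f\ge0$ be smooth, not identically zero, and supported in $[0,\ell]$. Let $Z$ solve (\ref{SHE}) with $\mu=f\,dx$. On an extension of the probability space of $X$ there is a process $Z^{(N)}(y)$, $y\in[0,\ell]$, which converges in law to $e^{t/24}Z(y,t)$ as $N\to\infty$, and such that for all $y$ and $u>0$
\begin{equation}\label{ZY}
\P\Big(\Big|\log Z^{(N)}(y)-\log\int f(x)Y(x,y)\,dx\Big|>u\Big)\le3e^{-u/2}.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app:she}.

We admit all initial measures, possibly depending on $t$, for which
\begin{equation}\label{init}
\mu([-\alpha^2,\alpha^2])\ge e^{-\alpha b},\qquad \mu([x,x+1))\le e^{\alpha b+x^2/4t}\quad\text{for all }x\in\mathbb Z .
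\end{equation}
No regularity is required. The fixed point (\ref{FP}) is started from the same data, read on the unit scale:
\begin{equation}\label{h0}
\fh_0(x)=\log\mu([x,x+1))\ \text{ for }x\in\mathbb Z,\qquad \fh_0=-\infty\ \text{ elsewhere}.
\end{equation}

\begin{theorem}\label{thm}
Fix $R\ge1$ and $0<\theta_1<\dots<\theta_m\le1$. There is $t_0$ such that, for every $t\ge t_0$ and every $\mu$ satisfying (\ref{init}), one can couple $h$ and $\fh$ with
\begin{equation}\label{main}
\P\Big(\max_{j\le m}\ \sup_{|y|\le Rt^{2/3}}\Big|h(y,\theta_jt)+\frac{\theta_jt}{24}-\fh(y,\theta_jt)\Big|>(\log t)^9\Big)\le\frac{(\log t)^{20}}{t^{1/3}} .
\end{equation}
In particular, after division by $\alpha$, the two families of profiles are at L\'evy-Prokhorov distance at most $t^{-1/3}(\log t)^{20}$ for the supremum norm. For $\mu=\delta_0$ and $\theta_m=1$ this distance is at least $c\,t^{-1/3}$.
\end{theorem}

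Flat initial data satisfy (\ref{init}), and Brownian initial data do so with probability $1-O(1/t)$. In both cases $\fh$ may equally be started from $h(\cdot,0)$ itself, since by the localization in Section~\ref{sec:multi} this changes $\fh$ only by $O(b)$.

For $n\le t$ points with $|x_i|\le Rt^{2/3}$, consider the generating function of \cite{PS} and the distribution function of the fixed point,
\[
G(\boldsymbol s)=\E\exp\Big(-\sum_{i=1}^ne^{h(x_i,t)+t/24-s_i}\Big),\qquad F(\boldsymbol s)=\P\big(\fh(x_i,t)\le s_i,\ i\le n\big).
\]
Theorem~\ref{thm} implies, for all $\boldsymbol s\in\mathbb R^n$ and all $\mu$ in (\ref{init}),
\begin{equation}\label{GF}
F(\boldsymbol s-2b^9)-2b^{20}t^{-1/3}\le G(\boldsymbol s)\le F(\boldsymbol s+2b^9)+2b^{20}t^{-1/3}.
\end{equation}
For the sharp wedge, $F$ is the $n$-point distribution of the Airy process, which is the limiting determinant of \cite{PS}. The Tracy-Widom density is bounded, so in this case $|G-F|\le C_n\,t^{-1/3}(\log t)^{20}$, with no factorization assumed.

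\section{Summation over eigenvectors}\label{sec:sum}

\subsection{Two sheets from one line ensemble}

Let $\nu_1(\tau)>\dots>\nu_N(\tau)$ be Dyson's Brownian motion started at the origin, with unit diffusivity and drift $\sum_{l\ne j}(\nu_j-\nu_l)^{-1}$. We center it at the edge,
\[
\lambda_j(\sigma)=\nu_j(T+\sigma)-2aT-a\sigma,\qquad|\sigma|\le\ell ,
\]
and write $\Lambda=\mathrm{diag}(\lambda_j)$ and $\gamma_j=\lambda_j-\lambda_{j+1}$. For $x,y\in[0,\ell]$ define
\begin{gather}
\Pi_k^\pm(y)=\lambda_1(\pm y)-\min_{0\le s_{k-1}\le\dots\le s_1\le y}\ \sum_{j=1}^{k-1}\gamma_j(\pm s_j),\label{Pi}\\
L_k(x,y)=\Pi_k^-(x)+\Pi_k^+(y)-\lambda_k(0),\qquad L=\max_{k\le N}L_k .\label{L}
\end{gather}
Here $\Pi_k^\pm(y)-\lambda_k(0)$ is a last passage value. It is the largest sum of increments of $\lambda_k,\dots,\lambda_1$ over consecutive intervals leading from $0$ to $\pm y$.

Next introduce the rates
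\[
r_{jl}=\frac1{4\sinh^2((\lambda_j-\lambda_l)/2)},\qquad r_j=\sum_{l\ne j}r_{jl}.
\]
Let $\Omega$ be anti-Hermitian with zero diagonal and $d\Omega_{jl}=\sqrt{r_{jl}}\,dw_{jl}$ for $j<l$. The $w_{jl}$ are standard complex Brownian motions, independent of each other and of $\lambda$. Define a unitary flow by
\begin{equation}\label{U}
dU_{\sigma_0,\sigma}=U_{\sigma_0,\sigma}\big(d\Omega-\tfrac12\mathrm{diag}(r_j)\,d\sigma\big),\qquad U_{\sigma_0,\sigma_0}=1 .
\end{equation}
Given $\lambda$, the flow has three properties.
\begin{itemize}
\item[(U1)] Increments over disjoint intervals are independent, and each is invariant in law under conjugation by diagonal unitaries.
\item[(U2)] By It\^o's formula, $\E(|U_{\sigma_0,\sigma}(i,j)|^2\mid\lambda)$ is the transition probability of the random walk on $\{1,\dots,N\}$ with the symmetric rates $r_{jl}$.
\item[(U3)] The process $U_{-\sigma,0}^*$ has the law of the flow built from $\lambda(-\sigma)$. Indeed, (\ref{U}) is the Stratonovich exponential of $\Omega$, and $\Omega^*=-\Omega$ has the law of $\Omega$.
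\end{itemize}

\begin{lemma}\label{lem:two}
(i) As $N\to\infty$, $L(x,y)$ converges in law to $\cL(x,0;y,t)$, uniformly on $[0,\ell]^2$.

(ii) For every $N$, in law as functions on $[0,\ell]^2$,
\begin{equation}\label{YU}
Y(x,y)=\big\|e^{\Lambda(-x)/2}\,U_{-x,0}\,e^{-\Lambda(0)/2}\,U_{0,y}\,e^{\Lambda(y)/2}\big\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
(i) This is the representation of \cite{DS} at finite $N$. We derive it from \cite{DOV}. Let $W$ be the melon, or continuous RSK image, of $N$ independent Brownian motions, and let $W^*$ be the melon of the same environment reversed at time $T$. Both are Dyson Brownian motions \cite{OY}, and $W^*(T)=W(T)$. We need two deterministic facts from \cite[Sections 4 and 5]{DOV}.
\begin{itemize}
\item Last passage values from line $N$ to line $1$, for one path or several disjoint paths, are the same in $W$ as in the original environment.
\item The last passage value in $W$ from $(x,N)$ to $(T,k)$ equals $W_k(T)$ minus the smallest sum of increments of $W^*$ along a path of nondecreasing index from $(T-x,1)$ to $(T,k)$.
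\end{itemize}
By the first fact, $W^*$ is a function of $W|_{[0,T]}$. By the Markov property, the path $\nu$ which equals $W^*$ up to time $T$ and $W$ afterwards is again Dyson's Brownian motion. Splitting a path in $W$ at time $T$, we find that the Brownian last passage value from $(x,N)$ to $(T+y,1)$ is $2aT+a(y-x)+L(x,y)$. Now (i) is the convergence of Brownian last passage percolation to the Airy sheet \cite[Theorem 1.3]{DOV}, since $T^{1/2}N^{-1/6}=\alpha$ and $2TN^{-1/3}=2\alpha^2$.

(ii) Put $M=XX^*$ and $\varrho_j=(N+1)/2-j$. Let $\P^0$ be the law under which $B_j$ has drift $-\varrho_j$. Under $\P^0$, It\^o's formula gives
\[
dM=X\,dH\,X^*+\tfrac N2M\,d\tau
\]
with $H$ a standard Hermitian Brownian motion. Hence $M$ has the law of $\Xi\Xi^*$, where $d\Xi=\Xi\circ dH/2$ and $\Xi_0=1$. This law is invariant under unitary conjugation. The field $\|X_x^{-1}X_\tau\|^2=\mathrm{tr}(M_x^{-1}M_\tau)$ is unchanged by such a conjugation.

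Up to time $T'=T+\ell$, the density $d\P/d\P^0$ is $e^{|\varrho|^2T'/2}\prod_jX_{T'}(j,j)^{2\varrho_j}$. This is a function of $M_{T'}$, and to compute the law of $Y$ we may average it over conjugations. By the formula for the spherical functions of a complex group \cite[Chapter IV]{Hel}, the average is
\begin{equation}\label{weight}
e^{|\varrho|^2T'/2}\prod_{j<l}\frac{(\nu_j-\nu_l)/2}{\sinh((\nu_j-\nu_l)/2)},
\end{equation}
where the $e^{\nu_j}$ are the eigenvalues of $M_{T'}$. So we may replace $X$ by $\Xi$ in (\ref{Y}) if we insert the weight (\ref{weight}).

Write $\Xi\Xi^*=Ve^{\nu}V^*$, with $\nu$ diagonal and the phases of the eigenvectors fixed by parallel transport. In this frame the increment of $\Xi\Xi^*$ is $e^{\nu/2}(dH'+\frac N2d\tau)e^{\nu/2}$, with $H'$ a Hermitian Brownian motion. Second order perturbation theory, as in \cite{NRW}, gives
\begin{equation}\label{coth}
d\nu_j=dH'_{jj}+\tfrac12\sum_{l\ne j}\coth\frac{\nu_j-\nu_l}2\,d\tau ,
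\end{equation}
and shows that $V$ solves the equation in (\ref{U}) with $d\Omega_{jl}=dH'_{jl}/(2\sinh((\nu_l-\nu_j)/2))$. These off-diagonal noises are independent of $\nu$.

The process $\tilde\Xi_\tau=(\Xi_{T-\tau}^{-1}\Xi_T)^*$, $\tau\le T$, is a copy of $\Xi$, independent of the increments of $H$ after time $T$. Let $\tilde V$ be its eigenvector frame. Define $\nu$ from $\tilde\Xi$ for $\tau\le T$ and from $\Xi$ for $\tau\ge T$. The two definitions agree at $T$, so $\nu$ solves (\ref{coth}) throughout. Choose the phases of $V_T$ so that $\Xi_T=V_Te^{\nu(T)/2}\tilde V_T^*$. Up to unitary factors on the left and on the right, the matrix
\[
\Xi_x^{-1}\Xi_{T+y}=\tilde\Xi_{T-x}^*\,\Xi_T^{-1}\,\Xi_{T+y}
\]
is then equal to
\[
e^{\nu(T-x)/2}\,(\tilde V_{T-x}^*\tilde V_T)\,e^{-\nu(T)/2}\,(V_T^*V_{T+y})\,e^{\nu(T+y)/2}.
\]
Given $\nu$, the two bracketed processes are independent and distributed as $U_{-x,0}$ and $U_{0,y}$. The weight (\ref{weight}) leaves this conditional law unchanged. On $\nu$ it acts as the Doob transform which turns (\ref{coth}) into Dyson's Brownian motion, as in \cite{BJ}. Centering gives (\ref{YU}).
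\end{proof}

From now on $Y$ is realized by (\ref{YU}), so that $Y$ and $L$ live on the same space. We compare them on the following event.

\begin{lemma}\label{lem:good}
There is an event $\cE$, determined by $\lambda$, with $\P(\cE^c)\le Cb^{19}/\alpha$, on which the following hold for all $\sigma,\sigma'\in[-\ell,\ell]$.
\begin{itemize}
\item[(a)] $|\lambda_1(0)|\le\alpha b$, and $\lambda_k(0)\le-c\alpha k^{2/3}$ for $K<k\le N$.
\item[(b)] For $j\le k\le N$ and $\delta=|\sigma-\sigma'|$,
\[
|\lambda_j(\sigma)-\lambda_j(\sigma')|\le C\sqrt{(b+\log k)(\delta+1/k)}+\delta\big(2\ell/t+|\lambda_k(0)|/T\big).
\]
\item[(c)] For $j\le K$ one has $\gamma_j(\sigma)\ge20b$ and $|\lambda_j(\sigma)|\le\ell$, and $\lambda_j$ varies by at most $Cb$ on each unit interval.
\item[(d)] $\sum_le^{-|\lambda_l(\sigma)-z|/8}\le D(\sigma)+|z|/(16\ell)$ for all real $z$, where $D\ge0$ and $\int_{-\ell}^\ell D\le Cb\ell$.
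\end{itemize}
Moreover, $\E\sum_le^{-|\lambda_l(\sigma)|/8}\le C$.
\end{lemma}

The proof is in Appendix~\ref{app:dyson}. On $\cE$, (b) and the Cauchy-Schwarz inequality give
\[
|\Pi_k^\pm(y)-\lambda_k(0)|\le C\sqrt{k\ell(b+\log k)}+2\ell^2/t+\ell|\lambda_k(0)|/T .
\]
For $k>K$ the first two terms on the right are at most $Cb^{-1/6}\alpha k^{2/3}$. With (a) we obtain
\begin{equation}\label{Lk}
L\ge L_1\ge-C\alpha b^2,\qquad L_k\le-c\alpha k^{2/3}\quad\text{for }k>K .
\end{equation}
So the maximum in (\ref{L}) is attained at some $k\le K$. By (c) it follows that
\begin{equation}\label{Lip}
|L(x,y)-L(x',y)|\le CKb\qquad\text{for }|x-x'|\le1 .
\end{equation}

\subsection{Upper bound}

Let $p^\pm_y(k,j)$ be the transition probability over $[0,y]$ of the walk with rates $r_{jl}(\pm\sigma)$, and set
\[
q_k^\pm(y)=\sum_jp_y^\pm(k,j)\,e^{\lambda_j(\pm y)} .
\]
When (\ref{YU}) is expanded and averaged, the cross terms in the middle index vanish by (U1). By (U2) and (U3),
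\begin{equation}\label{mean}
\E\big(Y(x,y)\mid\lambda\big)=\sum_{k=1}^Ne^{-\lambda_k(0)}\,q_k^-(x)\,q_k^+(y).
\end{equation}
This is a positive temperature version of (\ref{L}). The next lemma compares the two term by term, although the rates are unbounded.

\begin{lemma}\label{lem:shallow}
For all $k$ and all $y\in[0,\ell]$, one has $q_k^\pm(y)\le t^k\exp\Pi_k^\pm(y)$.
\end{lemma}

\begin{proof}
We treat the sign $+$. Put $u_j(\sigma)=p^+_\sigma(k,j)$. Let $\bar u_i=\max_{j\le i}u_j$ for $i<k$, and $\bar u_k=1$. Define
\[
d_i(\sigma)=\min_{0\le s_{k-1}\le\dots\le s_i\le\sigma}\ \sum_{j=i}^{k-1}\gamma_j(s_j),\qquad d_k=0 .
\]
Then $d_i$ is nonincreasing in $\sigma$, and $d_i\le d_l+\lambda_i-\lambda_l$ for $i\le l\le k$. We prove $\bar u_i\le t^{k-i}e^{-d_i}$ by descending induction on $i$. The case $i=k$ is trivial.

Fix $\sigma$ and let $\sigma_0$ be the last time in $[0,\sigma]$ at which $\gamma_i\le1$. Then
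\[
\bar u_i(\sigma_0)\le\bar u_{i+1}(\sigma_0)\le3\,t^{k-i-1}e^{-d_i(\sigma)} .
\]
If there is no such time, take $\sigma_0=0$, where $\bar u_i=0$. On $(\sigma_0,\sigma)$ we have $r_{jl}\le3e^{\lambda_l-\lambda_i}$ for $j\le i<l$. Now $u_j'=\sum_lr_{jl}(u_l-u_j)$, and at an index $j$ that realizes $\bar u_i$ only the terms $l>i$ can be positive. Using $\sum_{l\ge k}u_l\le1$, we get almost everywhere on this interval
\[
\bar u_i'\le3\sum_{l=i+1}^ke^{\lambda_l-\lambda_i}\,\bar u_l\le6\,t^{k-i-1}e^{-d_i(\sigma)} .
\]
Since $3+6\ell\le t$, the induction closes. Finally,
\[
q_k^+(y)\le\sum_{i\le k}\bar u_i(y)\,e^{\lambda_i(y)}\le t^ke^{\lambda_1(y)-d_1(y)} .\qedhere
\]
\end{proof}

For $K<k\le\alpha^2$ we have $2kb\le2b\alpha^{2/3}k^{2/3}$, so (\ref{Lk}) gives $L_k+2kb\le L$. Hence on $\cE$
\begin{equation}\label{shallow}
\sum_{k\le\alpha^2}e^{-\lambda_k(0)}q_k^-(x)q_k^+(y)\le e^{L(x,y)+CKb}.
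\end{equation}

Lemma~\ref{lem:shallow} is of no use for $k$ of order $t$ and beyond, where the gaps are no longer large. For the remaining terms we use the forward-backward martingale method of Lyons and Zheng \cite{LZ}, with exponential weights in the manner of Davies \cite{Dav}. Define
\[
S^\pm(y)=\sum_{k:\ \lambda_k(0)\le0}e^{-2\lambda_k(0)/3}\,q_k^\pm(y).
\]
By (a), on $\cE$,
\begin{equation}\label{deep}
\sum_{k>\alpha^2}e^{-\lambda_k(0)}q_k^-(x)q_k^+(y)\le e^{-c\alpha^{7/3}}S^-(x)S^+(y).
\end{equation}

\begin{lemma}\label{lem:deep}
For all $y\in[0,\ell]$, one has $\E(\mathbf 1_\cE\, S^\pm(y))\le e^{Cb\ell}$.
\end{lemma}

\begin{proof}
Let $J$ be the walk with rates $r_{jl}$ and uniform initial law. Given $\lambda$, it stays uniform, and its time reversal has the same rates. Thus $(\lambda,J)$ is a Markov process in both time directions. The forward and backward drifts of $\lambda_j$ are
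\[
D_j^+=\sum_{l\ne j}\frac1{\lambda_j-\lambda_l}-a,\qquad D_j^-=\sum_{l\ne j}\frac1{\lambda_j-\lambda_l}-\frac{\nu_j(T+\sigma)}{T+\sigma}+a .
\]
The singular sums cancel in the difference. For large $N$,
\[
|D_j^+-D_j^-|=\frac{|\lambda_j-a\sigma|}{T+\sigma}\le1+\frac{|\lambda_j|}{16\ell}.
\]

Put $\zeta=\lambda_J$, $\beta(\sigma)=\frac34+\frac\sigma{8\ell}$ and $\phi=\beta\zeta$. Define
\[
\Psi^\pm=\frac{\zeta}{8\ell}\pm\beta D_J^\pm+\frac{\beta^2}2+\sum_{l\ne J}r_{Jl}\big(e^{\pm\beta(\lambda_l-\zeta)}-1\big).
\]
By It\^o's formula, $\exp(\phi(\sigma)-\int_0^\sigma\Psi^+)$ is a positive local martingale in forward time, and $\exp(-\phi(\sigma)-\int_\sigma^y\Psi^-)$ is one in backward time. Therefore $\exp(\phi(y)-\phi(0)-\int_0^y\Psi^\pm)$ has conditional mean at most one, given the state at time $0$ for the sign $+$ and given the state at time $y$ for the sign $-$.

Let $\Psi=\frac12(\Psi^++\Psi^-)$. The Cauchy-Schwarz inequality and the last assertion of Lemma~\ref{lem:good} give
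\begin{equation}\label{CS}
\E\exp\Big(-\frac{|\zeta(0)|+|\zeta(y)|}{16}+\phi(y)-\phi(0)-\int_0^y\Psi\Big)\le\Big(\E e^{-|\zeta(0)|/8}\ \E e^{-|\zeta(y)|/8}\Big)^{1/2}\le\frac CN .
\end{equation}
Since $\beta\le\frac78$,
\[
r_{jl}\big(\cosh(\beta(\lambda_j-\lambda_l))-1\big)\le\tfrac12e^{-|\lambda_j-\lambda_l|/8}.
\]
On $\cE$ we have $\zeta\le\ell$, so (d) yields
\[
\Psi\le\frac\zeta{8\ell}+\frac{|\zeta|}{16\ell}+1+\frac D2\le D+2 .
\]
Hence, on $\cE\cap\{\zeta(0)\le0\}$, the exponent in (\ref{CS}) is at least $-\frac23\zeta(0)+\zeta(y)-Cb\ell$. Given $\lambda$, the mean of $\mathbf 1_{\{\zeta(0)\le0\}}e^{-2\zeta(0)/3+\zeta(y)}$ is $S^+(y)/N$. This proves the bound for $S^+$. For $S^-$, reflect $\sigma$ and exchange the roles of $D^+$ and $D^-$.
\end{proof}

Note that $b\ell$ is of order $b^2\alpha^2$, which is much smaller than $\alpha^{7/3}$.

\subsection{Lower bound}

It remains to exclude cancellations in (\ref{YU}).

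\begin{lemma}\label{lem:lower}
On $\cE$, for all $x,y\in[1,\ell]$,
\[
\P\big(Y(x,y)<e^{L(x,y)-CKb}\mid\lambda\big)\le t^{-5}.
\]
\end{lemma}

\begin{proof}
All probabilities are conditional on $\lambda$. By (c) and (d), for $j\le K$,
\begin{equation}\label{small}
\int_{-\ell}^\ell r_j\,d\sigma\le3t^{-35/2}\int_{-\ell}^\ell(D+1)\,d\sigma\le t^{-16}.
\end{equation}

\emph{Single entries.} Let $U=U_{\sigma_0,\sigma_1}$ be any increment. For $j\le K$ we have $\E U(j,j)=\exp(-\frac12\int r_j)$, and therefore
\begin{equation}\label{stay}
\E|U(j,j)-1|^2\le t^{-16}.
\end{equation}
For $j<K$ put $\Sigma=\int_{\sigma_0}^{\sigma_1}r_{j,j+1}$ and $E(\sigma)=\exp(\frac12\int_{\sigma_0}^\sigma r_j)$. By (\ref{U}),
\[
E(\sigma_1)\,U(j+1,j)=\int E\,d\Omega_{j+1,j}+\sum_{l\ne j}\int E\,\big(U_{\sigma_0,\sigma}(j+1,l)-\delta_{j+1,l}\big)\,d\Omega_{lj}.
\]
The first term is a complex Gaussian of variance at least $\Sigma$. The sum has variance at most $CKt^{-16}\Sigma$, for the following reasons.
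\begin{itemize}
\item For $l=j+1$ we use (\ref{stay}).
\item For $l>j+1$ we have $r_{lj}\le r_{j+1,j}$, and the walk leaves $j+1$ with probability at most $t^{-16}$.
\item For $l<j$ we use (\ref{small}) and the fact that the walk from $j+1$ enters $\{1,\dots,j\}$ with probability at most $j\Sigma$.
\end{itemize}
Consequently
\begin{equation}\label{jump}
\P\big(|U(j+1,j)|^2<c\,t^{-6}\Sigma\big)\le Ct^{-6}.
\end{equation}

\emph{Choice of a path.} Take $k\le K$ with $L=L_k$, and let $s_j$ be minimizers in (\ref{Pi}) for $\Pi^+_k(y)$. The windows
\[
\Delta_j=(1-1/y)s_j+(k-1-j)/k+[0,1/k],\qquad j<k,
\]
lie in $[0,y]$, have disjoint interiors, and occur in the order $\Delta_{k-1},\dots,\Delta_1$. Every point of $\Delta_j$ is within distance one of $s_j$. Since $r_{j,j+1}\ge e^{-\gamma_j}$, (c) gives
\[
\int_{\Delta_j}r_{j,j+1}\ge e^{-\gamma_j(s_j)-Cb}.
\]
Choose windows in $[-x,0]$ in the same way; there (\ref{jump}) applies through (U3).

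Cut $[-x,y]$ at $0$ and at the ends of all windows. This gives at most $4k$ pieces. The $(1,1)$ entry $\mathcal M$ of $U_{-x,0}e^{-\Lambda(0)/2}U_{0,y}$ becomes a sum over paths of indices. Consider the path that goes from $1$ to $k$ and back to $1$, moving by one step in each window and resting elsewhere. By (\ref{stay}) and (\ref{jump}), except with probability $CKt^{-6}$, its term $\mathcal M_0$ satisfies
\begin{equation}\label{M0}
e^{\lambda_1(-x)+\lambda_1(y)}|\mathcal M_0|^2\ge e^{L_k(x,y)-CKb}.
\end{equation}

\emph{Random phases.} By (U1), inserting independent uniform diagonal unitaries between consecutive pieces does not change the joint law of $|\mathcal M|$ and $|\mathcal M_0|$. Let $z_i$ be the phase that the chosen path meets at the $i$-th cut. Then $\mathcal M$ is affine in each $z_i$, and the coefficient of $\prod_iz_i$ is $\mathcal M_0$. For $z$ uniform on the unit circle and complex $p,p'$, one has $\E|pz+p'|^{-1/2}\le C|p|^{-1/2}$. By iteration, the average of $|\mathcal M|^{-1/2}$ over the phases is at most $C^{4k}|\mathcal M_0|^{-1/2}$. So $|\mathcal M|\ge t^{-12}C^{-8k}|\mathcal M_0|$ except with probability $t^{-6}$.

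Since $Y(x,y)\ge e^{\lambda_1(-x)+\lambda_1(y)}|\mathcal M|^2$, the lemma follows from (\ref{M0}).
\end{proof}

\section{Coupling and $n$-point generating function}\label{sec:gen}

\subsection{One time step}

Let $Z(x,s;y,s')$ be the propagator of (\ref{SHE}), and put
\[
\cH(x,y)=\log Z(x,0;y,t)+t/24,\qquad \xi(x,y)=\cH(x,y)+(y-x)^2/2t .
\]
We use the following known facts. The propagator is continuous and positive, satisfies the Chapman-Kolmogorov equation, and gives the solution from $\mu$ by integration. It is totally positive, so that
\begin{equation}\label{quad}
\cH(x,y)+\cH(x',y')\ge\cH(x,y')+\cH(x',y)\qquad\text{for }x\le x',\ y\le y'.
\end{equation}
The law of $\xi$ is invariant under shifts of either argument and under their exchange. For these statements see \cite{AJRS}. By \cite{CG1,CG2} and \cite[Theorem 1.3]{CGH}, for $t\ge1$ and $0<\delta\le t^{2/3}$,
\begin{equation}\label{tails}
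\P\big(|\xi(0,0)|>u\alpha\big)+\P\Big(\sup_{0\le y\le\delta}|\xi(0,y)-\xi(0,0)|>u\sqrt\delta\Big)\le Ce^{-cu}.
\end{equation}
The symmetries, (\ref{quad}) and (\ref{tails}) also hold with $\cL(x,0;y,t)$ in place of $\cH$ \cite{DOV,DV}.

By (\ref{quad}), the mixed difference of $\cH$ over a rectangle inside a square lies between zero and the mixed difference over the square. So the oscillation of $\xi$ on a square of side $\delta$ is at most a constant times the sum of $\delta^2/t$ and its oscillations on the four sides. Apply this with $\delta=t^{2/3}$ and with $\delta=1$, and take union bounds. With probability at least $1-1/t$,
\begin{equation}\label{reg}
\begin{gathered}
|\xi(x,y)|\le C\alpha\log(t+|x|+|y|)\quad\text{for all }x,y,\\
\cH\text{ varies by at most $Cb$ on each unit square in }[-t,t]^2 .
\end{gathered}
\end{equation}
The same is true for $\cL$.

\begin{lemma}\label{lem:step}
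Let $I=\{1,\dots,\ell-1\}$, and let $g:I\to[-\infty,\infty)$ be not identically $-\infty$. There is a coupling of $\cH$ and $\cL(\cdot,0;\cdot,t)$ such that, except with probability $Cb^{19}/\alpha$,
\[
\Big|\max_{i\in I}\big(g(i)+\cH(i,y)\big)-\max_{i\in I}\big(g(i)+\cL(i,0;y,t)\big)\Big|\le Cb^8\qquad\text{for all }y\in I .
\]
\end{lemma}

\begin{proof}
Fix a smooth probability density $\chi\le2$ supported in $[0,1]$, and put
\[
f=\sum_{i\in I}e^{g(i)}\chi(\cdot-i),\qquad g_L(y)=\max_{i\in I}\big(g(i)+L(i,y)\big).
\]

By Lemma~\ref{lem:deep} and Markov's inequality, outside a subset of $\cE$ of probability $1/t$,
\[
\int_0^\ell S^-(x)\,dx+\sum_{y\in I}S^+(y)\le e^{Cb\ell}.
\]
Then (\ref{mean}), (\ref{shallow}), (\ref{deep}) and (\ref{Lip}) give
\[
\E\Big(\int f(x)Y(x,y)\,dx\ \Big|\ \lambda\Big)\le\sum_{i\in I}e^{g(i)}\Big(e^{L(i,y)+CKb}+e^{-c\alpha^{7/3}}\Big)\le e^{g_L(y)+CKb},
\]
where the last step uses (\ref{Lk}). For each $y$, the integral exceeds $t^2$ times this bound with probability at most $t^{-2}$.

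For the opposite bound, let $i$ attain $g_L(y)$. This index is determined by $\lambda$. By Lemma~\ref{lem:lower}, (\ref{Lip}) and Markov's inequality, except with probability $2t^{-5}$, we have $Y(x,y)\ge e^{L(i,y)-CKb}$ on a set that carries half the mass of $\chi(\cdot-i)$.

Now attach the process $Z^{(N)}$ of Lemma~\ref{lem:she} by sampling it from its conditional law given $Y$, and use (\ref{ZY}) with $u=4b$. A union bound over $y\in I$ gives
\[
\P\Big(\max_{y\in I}|\log Z^{(N)}(y)-g_L(y)|\le Cb^8\Big)\ge1-Cb^{19}/\alpha .
\]
By Lemmas~\ref{lem:she} and~\ref{lem:two}, the pair $(\log Z^{(N)},L)$, restricted to $I$ and $I^2$, has a subsequential limit as $N\to\infty$. The event above is closed, so the bound holds in the limit. The marginals of the limit are those of $\log\int f(x)e^{\cH(x,y)}dx$ and $\cL(i,0;y,t)$. Sample the full sheets conditionally on these values. By (\ref{reg}), $\log\int f(x)e^{\cH(x,y)}dx$ differs from $\max_i(g(i)+\cH(i,y))$ by at most $Cb$.
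\end{proof}

\subsection{General initial data and several times}\label{sec:multi}

We prove (\ref{main}). Constants may now depend on $R$ and the $\theta_j$. Put $\theta_0=0$, and let $\cH_j$ and $\cL_j$ be the sheets of the time interval $[\theta_{j-1}t,\theta_jt]$. We may assume that all of them satisfy (\ref{reg}). With $x_j=y$,
\begin{equation}\label{CK}
e^{h(y,\theta_jt)+\theta_jt/24}=\int\mu(dx_0)\,dx_1\cdots dx_{j-1}\,\exp\sum_{i=1}^j\cH_i(x_{i-1},x_i).
\end{equation}

Let $\ell'=\lceil(bt)^{2/3}\rceil$ and $I'=\mathbb Z\cap[-\ell',\ell']$. Consider a path with $|y|\le Rt^{2/3}$ and $z=\max_i|x_i|\ge\ell'$. By (\ref{init}) and (\ref{reg}), the logarithm of the contribution of its unit cell to (\ref{CK}) is at most
\[
C\alpha\log(t+z)+\frac{(z+1)^2}{4t}-\frac{(z-1-|y|)^2}{2t}\le-\frac{z^2}{8t}.
\]
All such cells together contribute at most $\exp(-c\alpha b^{4/3})$. The paths with $|x_i|\le\alpha^2$ for $i<j$ contribute at least $\exp(-C\alpha b)$, so the far cells are negligible. The number of remaining cells is polynomial in $t$. With $g_0=\lfloor\fh_0\rfloor$ on $I'$, the second line of (\ref{reg}) gives
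\begin{equation}\label{disc}
h(y,\theta_jt)+\frac{\theta_jt}{24}=\max_{x_0,\dots,x_{j-1}\in I'}\Big(g_0(x_0)+\sum_{i=1}^j\cH_i(x_{i-1},x_i)\Big)+O(b),\qquad x_j=\lfloor y\rfloor .
\end{equation}
By the metric composition law of $\cL$, the same argument gives (\ref{disc}) for $\fh(y,\theta_jt)$, with $\cL_i$ in place of $\cH_i$.

The coupling is built recursively. On $I'$ define
\[
g_j(y)=\Big\lfloor\max_{x\in I'}\big(g_{j-1}(x)+\cH_j(x,y)\big)\Big\rfloor .
\]
Given the first $j-1$ pairs of sheets, sample $(\cH_j,\cL_j)$ from the coupling of Lemma~\ref{lem:step}, for the duration $(\theta_j-\theta_{j-1})t$ and the function $g_{j-1}$. This is possible after a translation, because $\ell'\ll b\alpha^2$. There are only countably many possible $g_{j-1}$, so no question of measurability arises.

The conditional marginals do not depend on the past. Hence the $\cH_j$ are independent with the correct laws, and so are the $\cL_j$. The map $g\mapsto\max_x(g(x)+\cL_j(x,\cdot))$ does not increase distances in the supremum norm, so the errors of the $m$ steps add. With (\ref{disc}), the total error is at most $Cb^8$, except with probability $Cb^{19}/\alpha$. This proves (\ref{main}) for large $t$.

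\subsection{Generating function and optimality}

Take $m=1$ and $\theta_1=1$, and suppose the error in (\ref{main}) is at most $b^9$. If $\fh(x_i,t)\le s_i-2b^9$ for all $i$, the exponential in the definition of $G$ is at least $1-ne^{-b^9}$. If $\fh(x_i,t)>s_i+2b^9$ for some $i$, it is at most $\exp(-e^{b^9})$. This proves (\ref{GF}).

The lower bound in Theorem~\ref{thm} reflects the known finite time shift for the sharp wedge \cite{SS}. Here is a short proof. Let $\tilde h=h(0,t)+t/24$, and let $a_1>a_2>\dots$ be the Airy point process. By \cite{BG},
\[
\E\exp(-e^{\tilde h-s})=\E\prod_k(1+e^{\alpha a_k-s})^{-1}.
\]
Thus $\tilde h+\omega_0$ has the law of $\max_k(\alpha a_k+\omega_k)$, where $\omega_0$ is a standard Gumbel variable and $\omega_1,\omega_2,\dots$ are standard logistic variables, all independent.

The difference $\max_k(\alpha a_k+\omega_k)-(\alpha a_1+\omega_1)$ is integrable and decreases to zero as $\alpha\to\infty$. Also $\E\omega_1=0$, while $\E\omega_0$ is Euler's constant $\gamma_{\rm E}$. Divide by $\alpha$, apply $\varphi=\tanh$, and expand to first order. This gives
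\[
\lim_{t\to\infty}\alpha\,\big(\E\varphi(a_1)-\E\varphi(\tilde h/\alpha)\big)=\gamma_{\rm E}\,\E\varphi'(a_1)>0 .
\]
Since $\varphi$ is bounded and Lipschitz, the L\'evy-Prokhorov distance is at least $c/\alpha$. The proof of Theorem~\ref{thm} is complete.

\section{Conclusions}

The KPZ height fluctuates on the scale $t^{1/3}$, yet it can be placed within a power of $\log t$ of the fixed point. The reason is visible in (\ref{L}) and (\ref{mean}). The two interfaces are a maximum and a sum built on the same Dyson lines, and only the top few lines contribute. The proof uses neither replicas nor the convergence theorems of \cite{QS,V,Wu}.

Some questions remain open. We have not optimized the powers of the logarithm, and we do not know whether they can be removed. The coupling depends on the initial condition, so it does not compare the full propagator with the Airy sheet. Finally, the number of times in Theorem~\ref{thm} is fixed. Since the errors of successive steps add, a coupling of this accuracy at all times would need a further idea.

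\appendix

\section{Gaussian vector and stochastic heat equation}\label{app:she}

We prove Lemma~\ref{lem:she}. Here $t$ and $f$ are fixed, and constants may depend on them. Let $w$ be a row of $N$ standard complex Brownian motions, independent of $X$. Put
\[
v(\tau)=\int_0^\tau\sqrt{f(x)e^{ax}}\,dw(x)\,X_x^{-1}X_\tau,\qquad Z^{(N)}(y)=e^{-2aT-ay}|v(T+y)|^2 .
\]
Given $X$, the vector $v(T+y)$ is complex Gaussian. So the ratio of $Z^{(N)}(y)$ to $\int f(x)Y(x,y)\,dx$ is a convex combination of standard exponential variables. Its mean is one, and by Jensen's inequality its moment of order $-\frac12$ is at most $\sqrt\pi$. This proves (\ref{ZY}).

\emph{Recursion in the index.} Let $\Phi_n=fe^{a\tau}+\sum_{j\le n}|v_j|^2$. From $dv=v\,dA+\sqrt{fe^{a\tau}}\,dw$, the process $|v_n|^2$ has drift $\frac12|v_n|^2+\Phi_{n-1}$ and quadratic variation rate $|v_n|^4+2|v_n|^2\Phi_{n-1}$. Set
\begin{gather*}
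\kappa=a-\tfrac12,\qquad\varepsilon=\kappa^{-2}-(\kappa+1)^{-2},\\
Z_n=(1+1/\kappa)^{-n}e^{-a\tau}\Phi_n,\qquad\rho_n=\kappa(1+1/\kappa)^{1-n}e^{-a\tau}|v_n|^2,
\end{gather*}
with all functions extended by zero to $\tau<0$. Then $Z_0=f$, $Z_n=(\kappa Z_{n-1}+\rho_n)/(\kappa+1)$, and
\[
d\rho_n=\kappa(Z_{n-1}-\rho_n)\,d\tau+\kappa(\kappa+1)\,dm_n,\qquad d\langle m_n\rangle=\varepsilon s_n\,d\tau,\qquad s_n=\frac{\rho_n^2+2\kappa\rho_nZ_{n-1}}{2\kappa+1}.
\]
The martingale $m_n$ is driven by the $n$-th columns of $A$ and $w$. So the $m_n$ are orthogonal. Moreover, $m_n$ remains a martingale given the $\sigma$-field $\mathcal G_{n-1}$ generated by the first $n-1$ columns at all times.

With $Q(\tau)=\kappa e^{-\kappa\tau}\mathbf 1_{\{\tau>0\}}$ and $P=(\kappa\delta_0+Q)/(\kappa+1)$, we obtain
\begin{equation}\label{rec}
\rho_n=Q*Z_{n-1}+(\kappa+1)\,Q*dm_n,\qquad Z_n=P*Z_{n-1}+Q*dm_n .
\end{equation}
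The probability measure $P$ has mean $\bar\tau=1/(\kappa(\kappa+1))$, variance $\varepsilon$, and third absolute central moment $O(\kappa^{-4})=o(\varepsilon)$. As $N\to\infty$,
\begin{equation}\label{lims}
N\varepsilon\to t,\qquad N\bar\tau-T\to0,\qquad N\log(1+1/\kappa)-aT\to\alpha^3/12=t/24 .
\end{equation}
Define $\bar Z(n\varepsilon,y)=Z_n(y+n\bar\tau)$, interpolated linearly in time and kept constant after time $N\varepsilon$. For $T>\ell$ we have $Z^{(N)}(y)=e^{-aT}(1+1/\kappa)^NZ_N(T+y)$. By (\ref{lims}) it suffices to show that $\bar Z$ converges in law to $Z$, locally uniformly.

\emph{Tightness.} With $k_j=P^{*j}*Q$, iteration of (\ref{rec}) gives
\[
Z_n=P^{*n}*f+\sum_{j<n}k_j*dm_{n-j}.
\]
In Fourier variables, $|\hat Q|^2=(1+q^2/\kappa^2)^{-1}$ and $|\hat P|^2=1-\varepsilon q^2|\hat Q|^2$. Therefore
\begin{equation}\label{four}
\varepsilon\sum_{j<n}|\hat k_j(q)|^2=\frac{1-|\hat P(q)|^{2n}}{q^2}\le\min(n\varepsilon,q^{-2}),\qquad\varepsilon\sum_{j<n}\|k_j\|_2^2\le C\sqrt{n\varepsilon}.
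\end{equation}
Fix $p\ge2$. Let $u_n$ and $u_n'$ be the suprema over $\tau\le\tau_1$ of the squared $L^p(\P)$ norms of $Z_n(\tau)$ and $\rho_n(\tau)$. They are finite for every finite $\tau_1$. Burkholder's inequality in (\ref{rec}) gives
\[
u_n'\le C\Big(u_{n-1}+u_n'/\kappa+\sqrt{u_n'u_{n-1}}\Big),
\]
so $u_n'\le Cu_{n-1}$ for large $N$. A second application gives
\[
u_n\le C+C\varepsilon\sum_{j<n}\|k_j\|_2^2\,u_{n-1-j}.
\]
By (\ref{four}), $\varepsilon\sum_j\|k_j\|_2^2e^{-z\varepsilon(j+1)}\le Cz^{-1/2}$. Weighting $u_n$ by $e^{-z\varepsilon n}$ with $z$ large, we conclude that $u_n\le C$ for $n\le N$, uniformly in $\tau_1$ and $N$.

In the moving frame, a space increment $\delta$ multiplies $\hat k_j$ by a factor of modulus at most $\min(2,\delta|q|)$. A time increment $\delta\in\varepsilon\mathbb N$ multiplies it by a factor of modulus at most $\min(2,\delta q^2)$, and adds $\delta/\varepsilon$ new terms. By (\ref{four}), the corresponding increments of $\bar Z$ have $L^p$ norms at most $C\delta^{1/2}$ and $C\delta^{1/4}$ for $\delta\le1$. Kolmogorov's criterion gives tightness.

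\emph{Identification.} Let $\psi$ be smooth with compact support. By (\ref{rec}), the increment of $\int\psi\bar Z\,dy$ in step $n$ is the sum of two terms. The first is $\varepsilon\int\psi_\varepsilon(y)\bar Z((n-1)\varepsilon,y)\,dy$, where $\psi_\varepsilon\to\frac12\psi''$ in $L^1$ by Taylor's formula. The second is a martingale difference for $(\mathcal G_n)$, with conditional variance
\[
\varepsilon\int\tilde\psi_\varepsilon(y)^2\,\E\big(s_n(y+n\bar\tau)\mid\mathcal G_{n-1}\big)\,dy ,
\]
where $\tilde\psi_\varepsilon=Q(-\cdot)*\psi\to\psi$ in $L^2$. By (\ref{rec}), $\E(\rho_n\mid\mathcal G_{n-1})=Q*Z_{n-1}$. The moment and increment bounds then show that $\E(s_n\mid\mathcal G_{n-1})-Z_{n-1}^2\to0$ in $L^1(\P)$, uniformly in $n$ and $\tau$.

Hence, for every limit point $Z$, the process
\[
\int\psi Z(\cdot,s)\,dy-\tfrac12\int_0^s\!\!\int\psi''Z\,dy\,ds'
\]
is a martingale with bracket $\int_0^s\int\psi^2Z^2\,dy\,ds'$. Also $Z(\cdot,0)=f$, and $Z$ has bounded second moments. This martingale problem characterizes the law of the solution of (\ref{SHE}) \cite{BeGi}. \qed

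\section{Estimates for Dyson's Brownian motion}\label{app:dyson}

We prove Lemma~\ref{lem:good} from three facts about the GUE.
\begin{itemize}
\item The number of eigenvalues in a set is a sum of independent Bernoulli variables \cite{AGZ}.
\item The rescaled top eigenvalues converge to the Airy point process \cite{AGZ}.
\item The mean number of eigenvalues in an interval differs from the semicircle prediction by at most an absolute constant \cite{GT}.
\end{itemize}
In the coordinates $\lambda$, the semicircle density vanishes at $z>0$ and is at most $C\sqrt{|z|/\alpha^3}$ at $z\le0$.

\emph{(a)} The bound on $\lambda_1(0)$ follows from the Tracy-Widom tails. For small $c$ and $k>K$, the mean number of points above $-c\alpha k^{2/3}$ is at most $k/e^2$. This number reaches $k$ with probability at most $e^{-k}$. So (a) fails with probability at most $1/t$.

\emph{(b)} The law of $\bar\lambda_j(\sigma)=(1+\sigma/T)^{-1/2}\nu_j(T+\sigma)-2aT$ does not depend on $\sigma$. Hence its increments are centered linear functionals of $\nu$. We bound them by log-concavity, as in \cite{Wu2}. Relative to independent Brownian motions, the density of $\nu$ at two times is proportional to two Vandermonde factors times the probability that the connecting bridges do not meet. By Pr\'ekopa's theorem this is log-concave. The Brascamp-Lieb variance inequality \cite{BL}, applied to all exponential tilts, gives
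\[
\E\,e^{z(\bar\lambda_j(\sigma)-\bar\lambda_j(\sigma'))}\le e^{z^2|\sigma-\sigma'|}\qquad\text{for real }z .
\]
Take a union bound over $k$, over $j\le k$, and over pairs of points of $k^{-1}\mathbb Z\cap[-\ell,\ell]$, and use dyadic chaining between neighboring points. Except with probability $1/t$,
\begin{equation}\label{mod}
|\bar\lambda_j(\sigma)-\bar\lambda_j(\sigma')|\le C\sqrt{(b+\log k)(|\sigma-\sigma'|+1/k)}\qquad\text{for all }j\le k\le N .
\end{equation}
Now $\lambda_j=(1+\sigma/T)^{1/2}\bar\lambda_j+p(\sigma)$, where $p$ is deterministic and $p'(\sigma)\to-\sigma/t$ uniformly as $N\to\infty$. Since $|\lambda_j(0)|\le\alpha b+|\lambda_k(0)|$, (b) follows for large $N$.

\emph{(c)} At each integer $\sigma$, the points $\bar\lambda_j(\sigma)/\alpha$ converge to the Airy point process. The mean number of Airy points above $-b^5$ is of order $b^{15/2}$. So at least $K+1$ points lie there, except with probability $e^{-cb^{15/2}}$.

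The two-point density of the Airy points is the Gram determinant of $\Ai(u+\cdot)$ and $\Ai(v+\cdot)$ in $L^2(\mathbb R_+)$. For $u,v\ge-b^5$ it is at most
\[
\|\Ai(u+\cdot)\|^2\,\|\Ai(u+\cdot)-\Ai(v+\cdot)\|^2\le Cb^{15/2}(u-v)^2\,\|\Ai(u+\cdot)\|^2 .
\]
The last factor is the one-point density. Hence two points above $-b^5$ are within distance $\delta$ with probability at most $Cb^{15}\delta^3$. Take $\delta=Cb/\alpha$ and sum over the $2\ell+1$ integer times. The total probability is at most $Cb^{19}/\alpha$. The bound (\ref{mod}) with $k=K+1$ extends the estimate on the gaps to all $\sigma$. The other two claims in (c) follow from (b) and $-\alpha b^5\le\lambda_j(0)\le\alpha b$.

\emph{(d)} Let $n_i(\sigma)$ be the number of $\lambda_l(\sigma)$ in $[i,i+1)$. Then $\E n_i\le C+C\sqrt{|i|/\alpha^3}$, which gives the last assertion of the lemma. Put $D_0=\sup_i(n_i-c|i|/\ell)\ge0$. Since $\E e^{n_i}\le e^{2\E n_i}$ and $\ell\le\alpha^3$,
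\[
\E e^{D_0}\le\sum_{i\in\mathbb Z}\exp\Big(C+C\sqrt{|i|/\alpha^3}-c|i|/\ell\Big)\le C\ell .
\]
Jensen's inequality in $\sigma$ and Markov's inequality give $\int_{-\ell}^\ell D_0\le4b\ell$, except with probability $1/t$. Summing $n_i\le D_0+c|i|/\ell$ against $e^{-|i-z|/8}$ gives (d) with $D=C(D_0+1)$, provided $c$ is small. \qed

\begin{thebibliography}{99}
\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56 (1986).
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik, The KPZ fixed point, \emph{Acta Math.} 227 (2021).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem{PrS} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, \emph{J. Stat. Phys.} 108 (2002).
\bibitem{NQR} M. Nica, J. Quastel and D. Remenik, One-sided reflected Brownian motions and the KPZ fixed point, \emph{Forum Math. Sigma} 8 (2020).
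\bibitem{ACQ} G. Amir, I. Corwin and J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions, \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{SS} T. Sasamoto and H. Spohn, Exact height distributions for the KPZ equation with narrow wedge initial condition, \emph{Nucl. Phys. B} 834 (2010).
\bibitem{PS} S. Prolhac and H. Spohn, The one-dimensional KPZ equation and the Airy process, \emph{J. Stat. Mech.} (2011), arXiv:1101.4622.
\bibitem{ISS} T. Imamura, T. Sasamoto and H. Spohn, On the equal time two-point distribution of the one-dimensional KPZ equation by replica, arXiv:1305.1217.
\bibitem{QS} J. Quastel and S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{V} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.
\bibitem{Wu} X. Wu, The KPZ equation and the directed landscape, preprint (2023).
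\bibitem{BG} A. Borodin and V. Gorin, Moments match between the KPZ equation and the Airy point process, \emph{SIGMA} 12 (2016).
\bibitem{GS} V. Gorin and S. Sodin, The KPZ equation and moments of random matrices, arXiv:1801.02574.
\bibitem{DS} D. Dauvergne and F. Syed, Down-the-middle isometries for the Airy and KPZ sheets, arXiv:2609.26902.
\bibitem{OY} N. O'Connell and M. Yor, A representation for non-colliding random walks, \emph{Electron. Commun. Probab.} 7 (2002).
\bibitem{Hel} S. Helgason, \emph{Groups and Geometric Analysis}, Academic Press (1984).
\bibitem{NRW} J. R. Norris, L. C. G. Rogers and D. Williams, Brownian motions of ellipsoids, \emph{Trans. Amer. Math. Soc.} 294 (1986).
\bibitem{BJ} P. Bougerol and T. Jeulin, Paths in Weyl chambers and random matrices, \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{LZ} T. J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988).
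\bibitem{Dav} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} 109 (1987).
\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, preprint (2022).
\bibitem{CG1} I. Corwin and P. Ghosal, Lower tail of the KPZ equation, \emph{Duke Math. J.} 169 (2020).
\bibitem{CG2} I. Corwin and P. Ghosal, KPZ equation tails for general initial data, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{CGH} I. Corwin, P. Ghosal and A. Hammond, KPZ equation correlations in time, \emph{Ann. Probab.} 49 (2021).
\bibitem{DV} D. Dauvergne and B. Vir\'ag, Bulk properties of the Airy line ensemble, \emph{Ann. Probab.} 49 (2021).
\bibitem{BeGi} L. Bertini and G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).
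\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press (2010).
\bibitem{GT} F. G\"otze and A. Tikhomirov, The rate of convergence for spectra of GUE and LUE matrix ensembles, \emph{Cent. Eur. J. Math.} 3 (2005).
\bibitem{Wu2} X. Wu, Applications of optimal transport to Dyson Brownian motions and beyond, arXiv:2412.17389.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, \emph{J. Funct. Anal.} 22 (1976).
\end{thebibliography}

\end{document}
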